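\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\cnum}{{\mathbb C}}
\newcommand{\real}{{\mathbb R}}
\newcommand{\seisuu}{{\mathbb Z}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\zbar}{\overline{z}}
\newcommand{\Dtilde}{\widetilde{D}}
\newcommand{\htilde}{\widetilde{h}}
\newcommand{\Fbar}{\overline{F}}
\newcommand{\nbigb}{\mathcal{B}}
\newcommand{\nbigc}{\mathcal{C}}
\newcommand{\nbigd}{\mathcal{D}}
\newcommand{\nbige}{\mathcal{E}}
\newcommand{\nbigg}{\mathcal{G}}
\newcommand{\nbigo}{\mathcal{O}}
\newcommand{\nbigp}{\mathcal{P}}
\newcommand{\nbigq}{\mathcal{Q}}
\newcommand{\nbigr}{\mathcal{R}}
\newcommand{\nbigv}{\mathcal{V}}
\def\tr{\mathop{\rm tr}\nolimits}
\def\ord{\mathop{\rm ord}\nolimits}
\def\Gr{\mathop{\rm Gr}\nolimits}
\def\id{\mathop{\rm id}\nolimits}
\def\Hom{\mathop{\rm Hom}\nolimits}
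\def\End{\mathop{\rm End}\nolimits}
\newcommand{\pf}{\noindent{\bf Proof}\hspace{.1in}}
\newcommand{\qed}{\mbox{\rule{1.2mm}{3mm}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{rem}[thm]{Remark}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{The heat flow of Higgs bundles with a large Higgs field\\
and the motion of parabolic weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(E,\delbar_E,\theta)$ be a Higgs bundle of any rank on a compact
Riemann surface, whose spectral curve is reduced but may have arbitrary
singularities. We study the Donaldson--Simpson heat flow of
$(E,\delbar_E,t\theta)$ from a fixed initial metric as $t\to\infty$.
Away from the discriminant, the flow decouples after a time of order
$t^{-2}$. For bounded times it converges to an abelian heat flow with
logarithmic singularities on the normalized spectral curve.
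On a second time scale, of order $\log t$, the parabolic weights of
these singularities move. We prove that they are driven by the gradient
flow of a convex function of finitely many variables, which is defined
by obstacle problems in Bruhat--Tits buildings. For a stable Higgs
bundle of degree $0$, we also determine the limit at all later times.
\end{abstract}

\section{Introduction}

Let $X$ be a compact connected Riemann surface with a K\"ahler metric,
and let $(E,\delbar_E,\theta)$ be a Higgs bundle of rank $r\geq 2$ on it.
For a Hermitian metric $h$ with Chern curvature $R(h)$, and for
$t\geq 0$, put
\[
 K_t(h):=\sqrt{-1}\Lambda\bigl(R(h)+t^2[\theta,\theta^{\dagger}_h]\bigr).
\]
Thus $K_t(h)=0$ is the Hitchin equation of $(E,\delbar_E,t\theta)$
\cite{Hitchin}. Its heat flow is
\begin{equation}
\label{eq;flow}
 h^{-1}\del_sh=-2K_t(h).
\end{equation}
We fix a smooth metric $h_0$. By the work of Donaldson \cite{D85} and
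Simpson \cite{S88}, there is a unique solution $h_t(s)$ $(s\geq 0)$
with $h_t(0)=h_0$. Up to gauge transformations, it is the
Yang--Mills--Higgs flow. If the Higgs bundle is stable of degree $0$,
then $h_t(s)$ tends to a harmonic metric as $s\to\infty$.

Two limits of this family have been studied separately.
For fixed $t$, the limit $s\to\infty$ of a general Higgs bundle was
determined by Wilkin \cite{Wilkin}. For the harmonic metrics, that is,
for $s=\infty$, the limit $t\to\infty$ is the subject of the theory of
limiting configurations. It was begun by Mazzeo, Swoboda, Weiss and Witt
\cite{MSWW}. Mochizuki \cite{M} proved asymptotic decoupling in every
rank, and found the parabolic weights of the limit in rank two.
Smooth spectral curves of higher rank were treated by Fredrickson
\cite{F} and by Mochizuki and Szab\'o \cite{MS}.
See also \cite{HMNW,SS}.

Here we let $t$ go to $\infty$ along the whole flow.
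We know of no earlier work on this joint limit.
Our main result is that the parabolic weights are dynamical variables.
They take one value on bounded time intervals, and then move towards
equilibrium in a time of order $\log t$.

\subsection{Asymptotic decoupling}

Throughout, $\theta$ is generically regular semisimple: it has $r$
distinct eigenvalues outside a finite set $D\subset X$. We make no
assumption on the singularities of the spectral curve. Stability is
assumed only where we say so. Let $\pi_1,\ldots,\pi_r$ be the
projections onto the eigenlines, defined locally on $X\setminus D$.
Their Hilbert--Schmidt norms are at least $1$, and all of them equal
$1$ exactly when the eigenlines are orthogonal.

\begin{thm}[Theorem \ref{thm;decoupling}]
For any compact subset of $X\setminus D$ there are $C,\epsilon>0$,
independent of the initial metric, such that on this subset
\[
 \log|\pi_i|_{h_t(s)}\leq C\exp\bigl(-\epsilon t\min(1,\sqrt{s})\bigr)
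 \qquad(t\geq 1,\ s\geq t^{-2}).
\]
\end{thm}

\subsection{Convergence to the limiting flows}

\subsubsection{Abelian metrics}
\label{subsection;notation}

Let $p:\Sigma\to X$ be the normalization of the spectral curve, with
connected components $\Sigma_1,\ldots,\Sigma_m$, and put
$\Dtilde:=p^{-1}(D)$. We give $\Sigma$ the pulled back metric, with
area form $dA$. Let $L$ be the line bundle on $\Sigma$ which is the
image of $p^{\ast}E$ under the projection onto the tautological
eigenline. Let $A_c$ be the area of $\Sigma_c$, and $d_c$ the degree of
$L$ on $\Sigma_c$. Over $X\setminus D$ we have $E=p_{\ast}L$. So a
metric $k$ of $L$ over $\Sigma\setminus\Dtilde$ induces a metric
$p_{\ast}k$ of $E_{|X\setminus D}$ with orthogonal eigenlines.

Fix a smooth metric $k_{\ast}$ of $L$, flat near $\Dtilde$, and a
coordinate $z_Q$ centred at each $Q\in\Dtilde$. For weights
$w=(w_Q)\in\real^{\Dtilde}$ there is a unique metric $k^w$ of $L$ over
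$\Sigma\setminus\Dtilde$ with the following properties.
\begin{itemize}
\item $|z_Q|^{2w_Q}k^w$ extends to a smooth metric at $Q$.
\item On each $\Sigma_c$, the curvature of $k^w$ is a constant
 multiple of $dA$, and $\log(k^w/k_{\ast})$ has mean $0$.
\end{itemize}

We write the quotient metric of $L$ induced by $h_t(s)$ as
$e^{2u_t(s)}k_{\ast}$. Let $\alpha_t(s)\in\real^m$ be the vector of the
means of $u_t(s)$ over the components $\Sigma_c$. For
$\alpha\in\real^m$, let $\Psi_{\alpha}$ be the automorphism of
$E_{|X\setminus D}$ which multiplies $L_{|\Sigma_c}$ by
$e^{-\alpha_c}$. The normalized metric is
\[
 \htilde_t(s):=\Psi_{\alpha_t(s)}^{\ast}h_t(s).
\]

\subsubsection{The main theorem}

In \S\ref{subsection;weights} and \S\ref{subsection;V} we attach to
$(E,\theta)$ a Lipschitz map $w:\real^m\to\real^{\Dtilde}$ and a convex
$C^1$-function $V$ on $\real^m$, related by
\[
 \frac{\del V}{\del a_c}=d_c-\sum_{Q\in\Dtilde\cap\Sigma_c}w_Q(a).
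\]
No differential equation enters their definition. For $P\in D$, the
weights at $p^{-1}(P)$ are read from a broken geodesic of least energy
in the building of $GL_r$. Let $a(\tau)$ be the solution of
\begin{equation}
\label{eq;ode}
 \frac{da_c}{d\tau}=-\frac{2\pi}{A_c}\frac{\del V}{\del a_c}(a),
 \qquad a(0)=0.
\end{equation}

\begin{thm}
\label{thm;main}
As $t\to\infty$ the following holds. The metrics converge in the
$C^{\infty}$-sense on compact subsets of $X\setminus D$.
\begin{enumerate}
\item[{\rm (i)}]
 Locally uniformly in $s>0$, the metrics $h_t(s)$ converge to
 $p_{\ast}k(s)$. Here $k(s)$ is the abelian heat flow on $\Sigma$ with
 the weights $w(0)$. Its initial metric $k_0$ is obtained from $h_0$ by
 a pointwise ordinary differential equation
 {\rm(\S\ref{subsection;abelian})}.
\item[{\rm (ii)}]
 Locally uniformly in $\tau\geq 0$, we have
 $\alpha_t(\tau\log t)/\log t\to a(\tau)$. If $s_t\to\infty$ and
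 $s_t/\log t\to\tau<\infty$, then
 \[
  \htilde_t(s_t)\longrightarrow p_{\ast}k^{w(a(\tau))}.
 \]
\item[{\rm (iii)}]
 Suppose that $(E,\delbar_E,\theta)$ is stable of degree $0$. Then $V$
 has minimum points, and $w$ takes the same value $w^{\infty}$ at all
 of them. The metric $k^{w^{\infty}}$ is flat. If
 $s_t/\log t\to\infty$, then $\htilde_t(s_t)\to p_{\ast}k^{w^{\infty}}$.
\end{enumerate}
\end{thm}

There is no upper bound on $s_t$ in (iii), so the theorem follows the
flow all the way to the harmonic metric.

\subsubsection{The case of rank two}
\label{subsection;ranktwo}

Let $(E,\delbar_E,\theta)$ be stable of rank $2$ and degree $0$, with
eigenvalues $\pm\omega$ for a holomorphic one form $\omega$. Number
the two components so that $d_1\leq d_2$. At a zero $P$ of $\omega$,
let $m_P$ be its order, and $\ell_P$ the length of $p_{\ast}L/E$.
For $a\geq 0$, Mochizuki \cite{M} introduced
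\[
 \chi_P(a)=\min\bigl((m_P+1)a-\ell_P/2,\ 0\bigr).
\]
He proved that the harmonic metrics have the limiting weights
$-\chi_P(a_{E,\theta})$ on $\Sigma_1$, where $a_{E,\theta}$ is the root
of $d_1+\sum_P\chi_P$. By Remark \ref{rem;ranktwo}, the solution of
(\ref{eq;ode}) is $(a,-a)$ with
\[
 \frac{da}{d\tau}=-\frac{2\pi}{{\rm Area}(X)}
 \Bigl(d_1+\sum_P\chi_P(a)\Bigr),
\]
and the weights on $\Sigma_1$ at the time $\tau\log t$ are
$-\chi_P(a(\tau))$. So Mochizuki's rule is the equilibrium condition of
a law of motion. The weights start from $\ell_P/2$. If $d_1<d_2$, they
have not reached equilibrium at any finite $\tau$. In particular the
limits $t\to\infty$ and $s\to\infty$ do not commute.

\subsection{Method and limitations}

The decoupling estimate is a parabolic form of Simpson's main estimate
\cite{S90}, and its proof follows \cite[\S2.1]{M}. The main work is to
identify the weights. Near a singular point, the eigenvalues of
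$t\theta$ merge at several distances, each a different power of $t$.
We replace the Hitchin equation on these scales by a variational
problem in a building. We then show that its Euler--Lagrange
inequalities control the true solution, using the limiting filtrations
of Uhlenbeck--Yau \cite{UY} and Simpson \cite{S88}. No model solution
on $\cnum$ is needed.

Two earlier phenomena are similar in spirit. For a fixed semistable
bundle, Haiden, Katzarkov, Kontsevich and Pandit \cite{HKKP} reduced
the large time behaviour of the Yang--Mills flow to finite dimensional
gradient flows. Ginzburg--Landau vortices also move on a logarithmic
time scale \cite{JS}. There the positions move and the charges are
fixed, while here the opposite happens.

We do not treat non-reduced spectral curves or bases of higher
dimension, and we obtain no rate of convergence in Theorem
\ref{thm;main}.

\section{Asymptotic decoupling}

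\subsection{Basic inequalities}

In a local coordinate we write the K\"ahler metric as $\varrho|dz|^2$,
and $\theta=f\,dz$. Then $\Delta=4\varrho^{-1}\del_z\del_{\zbar}$ and
$K_t=K_0+2t^2\varrho^{-1}[f,f^{\dagger}]$. For a line bundle with a
holomorphic frame $e$, we have $K_0=-\Delta\log|e|$. We call a function
$\phi$ a subsolution if $(\del_s-\Delta)\phi\leq 0$. For a family of
metrics $h(s)$ put
\[
 \nbigd(h):=\tfrac12h^{-1}\del_sh+K_t(h).
\]

\begin{lem}
\label{lem;basic}
Let $v$ be a holomorphic section with $fv=\lambda v$. Where $v\neq 0$,
\begin{equation}
\label{eq;basic}
 (\del_s-\Delta)\log|v|\leq|\nbigd(h)|_{\rm op}
 -\frac{2t^2}{\varrho}\,\frac{|(f-\lambda)^{\dagger}v|^2}{|v|^2}.
\end{equation}
\end{lem}
\pf
We have $\Delta\log|v|\geq-h(K_0v,v)/|v|^2$ and
$\del_s\log|v|=h((\nbigd-K_t)v,v)/|v|^2$. Moreover
$h([f,f^{\dagger}]v,v)=|(f-\lambda)^{\dagger}v|^2$.
\hfill\qed

\vspace{.1in}

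Duals, sums and tensor products of solutions of (\ref{eq;flow}) are
solutions, and we apply the lemma to them freely. For two metrics put
\[
 \delta(h,h'):=\frac12\log
 \frac{\tr(h^{-1}h')+\tr(h'^{-1}h)}{2r}\geq 0.
\]
It vanishes only if $h=h'$. It differs from the distance
$\frac12|\log(h^{-1}h')|_{\rm op}$ by a bounded amount. Applying the
lemma to $(\id,\id)$ in $\Hom((E,h),(E,h'))\oplus\Hom((E,h'),(E,h))$,
we recover the comparison principle of \cite{D85,S88}:
\begin{equation}
\label{eq;comparison}
 (\del_s-\Delta)\delta(h,h')\leq|\nbigd(h)|+|\nbigd(h')|.
\end{equation}

\subsection{The main estimate for the heat flow}

\begin{thm}
\label{thm;decoupling}
Fix $M\geq 1$. Let $h$ solve {\rm(\ref{eq;flow})} on
$\{|z|<R\}\times(s_0-R^2,s_0]$, where $tR\geq M^{-1}$. Suppose that
$M^{-1}\leq\varrho\leq M$, and that the eigenvalues of $f$ satisfy
$|\lambda_i|\leq M$ and $|\lambda_i-\lambda_j|\geq M^{-1}$ $(i\neq j)$.
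Then $\log|\pi_i|\leq Ce^{-\epsilon tR}$ at $(0,s_0)$, where
$C,\epsilon>0$ depend only on $M$ and $r$.
\end{thm}
\pf
We use two facts of linear algebra from \cite[\S2.1]{M}.
\begin{enumerate}
\item[(a)] $|[f,f^{\dagger}]|\geq c(|f|^2-\sum|\lambda_i|^2)$.
\item[(b)] If $|f|$ is bounded, then $|\pi_i|\leq C$ and
 $|[f^{\dagger},\pi_i]|^2\geq c(|\pi_i|^2-1)$. The constants depend on
 the bound, $M$ and $r$.
\end{enumerate}
Apply (\ref{eq;basic}) to the section $f$ of $\End(E)$. By (a), we get
$(\del_s-\Delta)\log|f|^2\leq-ct^2|f|^2$ where $|f|^2\geq 2rM^2$. Put
\[
 \Gamma:=\frac{R^2}{(R^2-|z|^2)^2}+\frac{1}{s-s_0+R^2}.
\]
We have $|\del_s\Gamma|+|\Delta\Gamma|\leq C\Gamma^2$ and
$|d\Gamma|^2\leq C\Gamma^3$. So the function $b=B(1+t^{-2}\Gamma)$
satisfies $(\del_s-\Delta)\log b\geq-C\Gamma\geq-CB^{-1}t^2b$. It tends
to $\infty$ at the parabolic boundary. For large $B$ the maximum
principle gives $|f|^2\leq b$. Hence $|f|\leq C$ on
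$Z:=\{|z|\leq R/2\}\times[s_0-R^2/2,s_0]$.

Now apply (\ref{eq;basic}) to $\pi_i$. By (b), the function
$\varpi=\log|\pi_i|$ is bounded on $Z$, and
$(\del_s-\Delta+ct^2)\varpi\leq 0$ there. For small $\epsilon$,
\[
 \exp\bigl(-ct^2(s-s_0+R^2/2)\bigr)
 +\exp\bigl(\epsilon tR^{-1}(|z|^2-R^2/4)\bigr)
\]
satisfies the opposite inequality, because $tR\geq M^{-1}$. It is at
least $1$ on the parabolic boundary of $Z$. So a fixed multiple of it
dominates $\varpi$, which proves the claim.
\hfill\qed

\subsection{Compactness away from the discriminant}

\begin{prop}
\label{prop;compact}
Let $U\subset X\setminus D$ be a disc with holomorphic frames $e_i$ of
the eigenlines, and let $I$ be an open interval. For a sequence
$t\to\infty$, let $h$ be solutions of {\rm(\ref{eq;flow})} on
$U\times I$ such that the $\log|e_i|_h$ are bounded in $L^1_{\rm loc}$.
Then a subsequence converges in $C^{\infty}_{\rm loc}(U\times I)$. In
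the limit the $e_i$ are orthogonal, and $(\del_s-\Delta)\log|e_i|=0$.
\end{prop}
\pf
Let $e_i^{\ast}$ be the dual frame. Both $\log|e_i|$ and
$\log|e_i^{\ast}|$ are subsolutions, and their sum is $\log|\pi_i|$. On
a relatively compact cylinder this sum is $O(e^{-\epsilon t})$. Let
$v_i$ be the solution of the heat equation on this cylinder which
equals $\log|e_i|$ on the parabolic boundary. The maximum principle
gives
\[
 v_i-Ce^{-\epsilon t}\leq-\log|e_i^{\ast}|\leq\log|e_i|\leq v_i.
\]
So the $v_i$ are bounded in $L^1$, and hence locally bounded with all
derivatives. The matrix of $h$ differs locally from
${\rm diag}(e^{2v_i})$ by $O(e^{-\epsilon t/2})$.

In the variables $(tz,t^2s)$, this matrix satisfies a system
\[
 (\del_s-\Delta)h=-4\varrho^{-1}\del_{\zbar}h\,h^{-1}\del_zh+F(z,h),
\]
where $F$ is bounded with all derivatives. The oscillation of $h$ on
unit cylinders tends to $0$. For systems of this type, small
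oscillation implies interior H\"older estimates \cite{GS}, and then
bounds for all derivatives. Thus, in the original variables, each
derivative of $h$ is bounded by a power of $t$. By interpolation, all
derivatives of $h-{\rm diag}(e^{2v_i})$ are exponentially small.
\hfill\qed

\section{Local models}
\label{section;local}

\subsection{Setting}

In this section $(E,\theta)$ is a Higgs bundle on a neighbourhood of
$\{|\zeta|\leq 1\}$. We assume that it has a meromorphic frame
$e_1,\ldots,e_r$, regular for $\zeta\neq 0$, such that
\[
 \theta=f\,d\zeta/\zeta,\qquad fe_i=\lambda_ie_i,
\]
where the $\lambda_i$ are distinct for $\zeta\neq 0$. Note that $f$
vanishes at $\zeta=0$.

Let $\kappa_1<\cdots<\kappa_q$ be the values of
$\ord(\lambda_i-\lambda_{i'})$ for $i\neq i'$, and put $\kappa_0=0$.
For $0\leq j\leq q$, let $\nbigp_j$ be the partition of
$\{1,\ldots,r\}$ defined by the relation
$\ord(\lambda_i-\lambda_{i'})>\kappa_j$. So $\nbigp_0$ has one block,
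and $\nbigp_q$ consists of points. Let $1_B$ be the spectral projection
of a block $B$, and put
\[
 f_j:=f-\sum_{B\in\nbigp_j}\Bigl(\frac{1}{|B|}\sum_{i\in B}\lambda_i\Bigr)1_B,
 \qquad
 \nbigr_j:=\{1_B\mid B\in\nbigp_j\}\cup\{\zeta^{-\kappa_j}f_j\}.
\]

\subsection{An obstacle problem in the building}
\label{subsection;weights}

\subsubsection{Definition of the weights}

Let $\KK$ be the field of meromorphic germs at $0$. Let $\nbigb$ be the
set of the functions $N$ on $E\otimes\KK$ of the form
\[
 N\Bigl(\sum c_iv_i\Bigr)=\max_i\bigl(N(v_i)-\ord c_i\bigr)
\]
for some basis $(v_i)$, which is said to split $N$. This is the
extended Bruhat--Tits building of $GL_r(\KK)$. We use the following
standard facts \cite{Parreau}. Any two points $N,N'$ are split by a
common basis. The distance $d(N,N')^2=\sum(N(v_i)-N'(v_i))^2$ makes
$\nbigb$ a complete CAT(0) space, whose geodesics are linear in such a
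basis. For a flag in $E\otimes\KK$, passage to the induced norms on the
graded pieces does not increase distances.

For an endomorphism $g$, put $\|g\|_N:=\sup_{v\neq0}(N(gv)-N(v))$. It is
a continuous convex function of $N$. Let $N_0$ be the point which is
split by a holomorphic frame of $E$ and vanishes on it. For
$1\leq j\leq q$ we have the closed convex set
\[
 \nbigc_j:=\{N\in\nbigb\mid\|g\|_N\leq 0\ \mbox{ for all }g\in\nbigr_j\}.
\]
The set $\nbigc_q$ consists of the points split by $(e_i)$. We identify
it with $\real^r$ by $N\mapsto(N(e_i))$. It is contained in each
$\nbigc_j$. For $(N_1,\ldots,N_q)\in\prod\nbigc_j$ and $a\in\real^r$, set
\begin{equation}
\label{eq;V}
 \nbige:=\sum_{j=1}^q\frac{d(N_{j-1},N_j)^2}{2(\kappa_j-\kappa_{j-1})},
 \qquad
 \nbigv(a):=\frac{\kappa_q}{2}|a|^2
 +\min\bigl(\nbige-\langle a,N_q\rangle\bigr).
\end{equation}

\begin{lem}
\label{lem;convex}
The minimum in {\rm(\ref{eq;V})} is attained at a unique point. The
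function $\nbigv$ is convex with a Lipschitz gradient, and
\[
 w(a):=N_q-\kappa_qa=-\nabla\nbigv(a).
\]
\end{lem}
\pf
Move each $N_j$ along a geodesic of length $\delta_j$ parametrized by
$[0,1]$, and put $\delta_0=0$. By the quadrilateral comparison
\cite[\S2.1]{KS}, the second derivative of $d(N_{j-1},N_j)^2$ is at
least $2(\delta_j-\delta_{j-1})^2$. So that of $\nbige$ is at least
\[
 \sum_j\frac{(\delta_j-\delta_{j-1})^2}{\kappa_j-\kappa_{j-1}}
 \geq\max_j\frac{\delta_j^2}{\kappa_q}.
\]
By completeness, the minimizer exists and is unique. Let $G(b)$ be the
minimum of $\nbige$ under the condition $N_q=b$. Then
$G(b)-|b|^2/2\kappa_q$ is convex. Hence the Legendre transform
$G^{\ast}$ has the $\kappa_q$-Lipschitz gradient $N_q$, and
$\nbigv=\kappa_q|a|^2/2-G^{\ast}$ is convex.
\hfill\qed

\begin{lem}
\label{lem;lower}
Order the $e_i$ in any way. Let $\zeta^{\nu_i}e_i$ generate the graded
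pieces of $E$ for the resulting flag. Then
$\nbigv(a)\geq-\langle a,\nu\rangle$.
\end{lem}
\pf
We have $2\kappa_q\nbige\geq d(N_0,N_q)^2\geq|N_q-\nu|^2$. Now minimize
over $N_q\in\real^r$.
\hfill\qed

\begin{rem}
\label{rem;ranktwo}
Let $r=2$, and let $E$ be generated by $e_1+e_2$ and $\zeta^{\ell}e_2$.
Then $q=1$ and $d(N_0,b)^2=|b|^2-2\ell\min(b_1,b_2)+\ell^2$. Hence
$w_1+w_2=\ell$, and $w_1$ is the point of $[0,\ell]$ nearest to
$\ell/2-\kappa_1(a_1-a_2)/2$. In {\rm\S\ref{subsection;ranktwo}} we
have $\kappa_1=m_P+1$, so that $w_1(a,-a)=-\chi_P(a)$ for $a\geq 0$.
\hfill\qed
\end{rem}

\subsubsection{The Euler--Lagrange inequalities}

We now fix $a$ and the minimizer $(N_1,\ldots,N_q)$. For $0\leq j<q$,
both $N_j$ and $N_{j+1}$ are direct sums over the blocks of $\nbigp_j$.
So they are split by a common basis $v^j=(v^j_i)$ each of whose vectors
lies in one such block. We take $v^0$ to be a holomorphic frame of $E$.
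Define the velocities
\[
 \beta^j_i:=\frac{N_{j+1}(v^j_i)-N_j(v^j_i)}{\kappa_{j+1}-\kappa_j}.
\]
For $j=q$ put $v^q:=(e_i)$ and $\beta^q:=a$. We write
$\beta_I=\sum_{i\in I}\beta_i$.

Fix $1\leq j\leq q$, and let
\[
 \Gr:=\bigoplus_{c\in\real/\seisuu}\{N_j\leq c\}/\{N_j<c\},
\]
where the pieces for $c$ and $c-1$ are identified by multiplication by
$\zeta$. Both $v^{j-1}$ and $v^j$ induce bases of $\Gr$. Each
$g\in\nbigr_j$ induces a graded endomorphism $\overline{g}$. We call a
subspace of $\Gr$ invariant if it is preserved by all $\overline{g}$.

\begin{lem}
\label{lem;EL}
Let $\Fbar\subset\Gr$ be a graded invariant subspace. Let $S^+$ and
$S^-$ be the sets of the indices of its non-zero Pl\"ucker coordinates
in the bases $v^j$ and $v^{j-1}$, respectively. Then
\[
 \max_{I\in S^+}\beta^j_I\geq\min_{I\in S^-}\beta^{j-1}_I,
\]
with equality if $\Fbar=\Gr$.
\end{lem}
\pf
For small $\epsilon>0$, put $N^{\epsilon}(v):=N_j(v)-\epsilon$ if the
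class of $v$ belongs to $\Fbar$, and $N^{\epsilon}(v):=N_j(v)$
otherwise. It is split by any splitting basis of $N_j$ a part of which
spans $\Fbar$. Since $\Fbar$ is invariant and the values of $N_j$ are
discrete, we have $N^{\epsilon}\in\nbigc_j$.

Let $(v_i)$ split both $N_j$ and a point $N'$, and put
$\eta_i=N'(v_i)-N_j(v_i)$. It still splits both after we add to $v_i$ a
constant multiple of $\zeta^nv_{i'}$, provided that
$N_j(\zeta^nv_{i'})=N_j(v_i)$ and $\eta_{i'}\leq\eta_i$. By Gaussian
elimination we may thus arrange that $\Fbar$ is spanned by $v_i$
$(i\in I)$, where $I$ maximizes $\eta_I$ among the non-zero Pl\"ucker
coordinates. So the derivative of $\frac12d(N^{\epsilon},N')^2$ at
$\epsilon=0$ is $\max\eta_I$.

Apply this to $N'=N_{j\pm1}$. If $j=q$, then $\Fbar$ is spanned by some
of the $e_i$, and $-\langle a,N_q\rangle$ takes the place of the term
with $N_{j+1}$. The derivative of the function being minimized is
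$\max_{S^+}\beta^j_I-\min_{S^-}\beta^{j-1}_I$, and it is non-negative.
For $\Fbar=\Gr$ both signs of $\epsilon$ are allowed.
\hfill\qed

\subsection{The Dirichlet problem}

For $\alpha\in\real^r$ there is a unique smooth metric $H=H_{t,\alpha}$
on $\{|\zeta|\leq 1\}$ with $K_t(H)=0$ such that, on $|\zeta|=1$, the
$e_i$ are orthogonal of length $e^{\alpha_i}$
(\cite{D92}; see also \cite[Proposition 2.1]{LM}).

\begin{prop}
\label{prop;local}
Suppose that $t\to\infty$ and $\alpha/\log t\to a$. Then, locally
uniformly on $0<|\zeta|\leq 1$,
\[
 \log|e_i|_H-\alpha_i\to-w_i(a)\log|\zeta|,
 \qquad
 \log|e_i^{\ast}|_H+\alpha_i\to w_i(a)\log|\zeta|.
\]
\end{prop}

The proof takes the rest of this section. We use the Euclidean metric
of the coordinate $z=\log\zeta$, and put $x=\log|\zeta|$, $T=\log t$
and $T'=T+\sqrt{T}$. Constants are independent of $t$.

\subsubsection{Preliminary estimates}

\begin{lem}
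\label{lem;H}
Put $n_H^2:=|f|_H^2-\sum|\lambda_i|^2$. Uniformly in $t$ and $\alpha$,
\begin{equation}
\label{eq;H}
 \log|e_i|_H-\alpha_i\leq C|x|,\qquad
 \log|e_i^{\ast}|_H+\alpha_i\leq C|x|,\qquad
 \int_{|\zeta|\leq 1/2}t^2n_H^2\leq C.
\end{equation}
\end{lem}
\pf
For some $M$, the sections $\zeta^Me_i$ and $\zeta^Me_i^{\ast}$ are
holomorphic. The logarithms of their norms are subharmonic by
(\ref{eq;basic}). This gives the first two bounds.

Hence the subharmonic function
$\log|\zeta^{Mk}e_1\wedge\cdots\wedge e_k|_H-\sum_{i\leq k}\alpha_i$ is
bounded above on the disc, and bounded below on $|\zeta|=1/2$. Its
Riesz mass in $|\zeta|\leq1/2$ is therefore bounded. In the frame
obtained from $(e_i)$ by the Gram--Schmidt process, $f$ is upper
triangular. By (\ref{eq;basic}), the Riesz mass dominates the integral
of $2t^2\sum_{i\leq k<i'}|f_{ii'}|^2$. Sum over $k$.
\hfill\qed

\subsubsection{A piecewise flat metric}

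Put $x_j:=-T'/\kappa_j$ for $1\leq j\leq q$, and $x_0:=-\infty$,
$x_{q+1}:=0$. On $\{x_j-1\leq x\leq x_{j+1}+1,\ x\leq0\}$, let
$k^{(j)}$ be the flat metric for which $v^j$ is orthogonal and
\begin{equation}
\label{eq;kj}
 \log|v^j_i|=-xN_j(v^j_i)+(T'+\kappa_jx)\beta^j_i.
\end{equation}
The metric $k^{(0)}$ is smooth at $\zeta=0$. For $k^{(q)}$ we have
$\log|e_i|=T'a_i-w_i(a)x$. We glue $k^{(j-1)}$ and $k^{(j)}$ on
$|x-x_j|\leq1$ by a convex combination, with a fixed cut-off function
of $x-x_j$. For large $t$ this gives a smooth metric $k$ on the disc.

We first describe $k$ near $x=x_j$. Put $\xi=e^{-x_j}\zeta$ and
$y=\log|\xi|$. Multiply each vector $v$ of $v^j$ and of $v^{j-1}$ by the
multivalued function $\zeta^{N_j(v)}$. By (\ref{eq;kj}), the new vectors
have the lengths $\exp(\kappa_j\beta^j_iy)$ for $k^{(j)}$, and
$\exp(\kappa_j\beta^{j-1}_iy)$ for $k^{(j-1)}$. Both bases split $N_j$.
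So the transition matrix between the new frames, and its inverse,
contain only non-negative powers of $\zeta$. As $t\to\infty$ it tends
to the transition matrix between the two bases of $\Gr$. In the same
way, $g\in\nbigr_j$ tends to $\overline{g}$.

Thus $(E,k)$ converges smoothly on compact subsets of
$\cnum^{\ast}_{\xi}$ to a Hermitian holomorphic bundle
$(\nbigg,k_{\infty})$. The holomorphic sections of $\nbigg$ are the
multivalued $\Gr$-valued functions whose component of degree $c$ lies
in $\xi^{-c}\nbigo(\cnum^{\ast})$. For $y\geq1$ the basis $v^j$ of $\Gr$
is $k_{\infty}$-orthogonal with the lengths above. For $y\leq-1$ the
same holds for $v^{j-1}$.

\begin{lem}
\label{lem;k}
$K_0(k)$ is bounded, and it is supported in
$\bigcup_{j=1}^q\{|x-x_j|\leq1\}$. Moreover,
\[
 |K_t(k)-K_0(k)|_k\leq Ce^{-2\sqrt{T}}\min\bigl(1,e^{2(x-x_1)}\bigr).
\]
\end{lem}
\pf
The first claim follows from the description above. The blocks of
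$\nbigp_j$ are orthogonal for $k^{(j)}$ and $k^{(j+1)}$. So
$[f,f^{\dagger}]=[f_j,f_j^{\dagger}]$ for
$x_j+1\leq x\leq x_{j+1}+1$. For $j=q$ this is $0$.

Let $j<q$. The difference $f_j-f_{j+1}$ is a combination of the $1_B$
$(B\in\nbigp_{j+1})$ with coefficients of order at least
$\kappa_{j+1}$. Hence $\|f_j\|_{N_{j+1}}\leq-\kappa_{j+1}$. We also have
$\|f_j\|_{N_j}\leq-\kappa_j$. Let $N(\varkappa)$ be the geodesic from
$N_j$ to $N_{j+1}$, parametrized by
$\varkappa\in[\kappa_j,\kappa_{j+1}]$. By convexity,
$\|f_j\|_{N(\varkappa)}\leq-\varkappa$. For $\varkappa=T'/|x|$, the
right hand side of (\ref{eq;kj}) is $|x|N(\varkappa)(v_i^j)$. The
matrix of $f_j$ in the basis $v^j$ is independent of $t$. Therefore
\[
 |f_j|_{k^{(j)}}\leq C\exp\bigl(|x|\,\|f_j\|_{N(\varkappa)}\bigr)
 \leq Ce^{-T'}.
\]
For $j=0$ we have $\|f_0\|_{N_0}\leq-1$, which improves the bound by the
factor $e^{x-x_1}$. The gluing changes only the constants.
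\hfill\qed

\subsubsection{Subbundles of the limit}

\begin{lem}
\label{lem;degree}
Let $F\subset\nbigg$ be a holomorphic subbundle with invariant fibres,
and $\Pi$ the orthogonal projection onto it. If
$\del_{\zbar}\Pi\in L^2$, then
\[
 \int_{\cnum^{\ast}}
 \Bigl(2|\del_{\zbar}\Pi|^2-\tr\bigl(\Pi K_0(k_{\infty})\bigr)\Bigr)\geq0.
\]
For $F=\nbigg$ the integral is $0$.
\end{lem}
\pf
Choose a nowhere vanishing holomorphic section $\sigma$ of $\det F$. By
the Chern--Weil formula, the integrand is $\Delta\log|\sigma|$. It is
integrable, and non-negative for $|y|\geq1$. Form its potential with the
kernel $\log|1-\xi/\xi'|$ for $|\xi'|\geq1$, and $\log|1-\xi'/\xi|$ for
$|\xi'|<1$. This potential is at most $C(1+|y|)$, and it differs from
$\log|\sigma|$ by a harmonic function. So, after multiplying $\sigma$ by
the exponential of a holomorphic function, we have
$\log|\sigma|\leq C(1+|y|)$.

Then $\sigma$ is a finite sum $\sum\sigma_{\nu}\xi^{\nu}$, where
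$\nu\in\real$ and the $\sigma_{\nu}$ are homogeneous elements of an
exterior power of $\Gr$. Let $\nu$ be the largest exponent. The vector
$\sigma_{\nu}=\lim_{\xi\to+\infty}\xi^{-\nu}\sigma$ is the Pl\"ucker
vector of a graded invariant subspace $\Fbar$. Let $\phi(y)$ be the
mean of $\log|\sigma|$ on the circle $|\xi|=e^y$. Jensen's formula for
the individual coordinates of $\sigma$ gives
\[
 \phi(y)\geq(\nu+\kappa_j\beta^j_I)y-C\quad(y\geq1,\ I\in S^+),
 \qquad
 \phi(y)\geq(\nu+\kappa_j\beta^{j-1}_I)y-C\quad(y\leq-1,\ I\in S^-).
\]
The integral equals $2\pi(\phi'(\infty)-\phi'(-\infty))$, so it is
non-negative by Lemma \ref{lem;EL}. For $F=\nbigg$ it equals
$2\pi\kappa_j\sum_i(\beta^j_i-\beta^{j-1}_i)=0$.
\hfill\qed

\subsubsection{Comparison of the two metrics}

Write $H=k\,e^{2l}$, with $l$ self-adjoint. On $|\zeta|=1$ we have
$|l|=o(T)$. By Lemma \ref{lem;k}, the Green potential of $|K_t(k)|$ on
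the disc is $O(T)$. So (\ref{eq;comparison}) gives $|l|\leq CT$
everywhere.

Along the path $k\,e^{2\sigma l}$ $(0\leq\sigma\leq1)$, the derivative
of $\tr(lK_t)$ is
$-\frac12\Delta|l|^2+4|\del_{\zbar}l|^2+4t^2|[f,l]|^2$. Since
$K_t(H)=0$, we obtain
\begin{equation}
\label{eq;l}
 \tfrac12\Delta|l|^2\geq\nbigq(l)+\tr\bigl(lK_t(k)\bigr),
 \qquad
 \nbigq(l):=4\sum_{i,i'}\psi(l_i-l_{i'})\,|(\del_{\zbar}l)_{ii'}|_k^2.
\end{equation}
Here $\psi(\eta)=\int_0^1e^{2\sigma\eta}d\sigma$, the $l_i$ are the
eigenvalues of $l$, and the entry $(i,i')$ maps the $i'$-th eigenline to
the $i$-th.

\begin{lem}
\label{lem;flux}
For $1\leq j\leq q$, put $Y_j=\{|x-x_j|\leq\sqrt{T}\}$. Then
\[
 \liminf_{t\to\infty}\frac1T\int_{Y_j}
 \Bigl(\nbigq(l)+\tr\bigl(lK_0(k)\bigr)\Bigr)\geq0.
\]
\end{lem}
\pf
The second term contributes $O(1)$. So we may pass to a subsequence
which realizes the lower limit, and assume that
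$T^{-1}\int_{Y_j}\nbigq(l)$ is bounded. Put $u=l/T$. As $T\to\infty$,
the function $T\psi(T\eta)$ increases to $1/(2|\eta|)$ for $\eta<0$, and
to $\infty$ for $\eta\geq0$. Hence $u$ is bounded in $L^{\infty}$, and
locally in $L_1^2$. We may assume that $u\to u_{\infty}$ weakly in
$L^2_{1,{\rm loc}}(\cnum^{\ast})$, and almost everywhere.

This is the situation of \cite[Lemmas 5.4--5.7]{S88}, whose arguments
are local. They show the following.
\begin{itemize}
\item The eigenvalues of $u_{\infty}$ are constant.
\item For $\mu\in\real$, the sum $F_{\mu}$ of the eigenspaces with
 eigenvalues at most $\mu$ is a holomorphic subbundle of $\nbigg$.
\item The orthogonal projections $\Pi_{\mu}$ onto $F_{\mu}$ satisfy
 \[
  \int d\mu\int_{\cnum^{\ast}}2|\del_{\zbar}\Pi_{\mu}|^2
  \leq\liminf\frac1T\int_{Y_j}\nbigq(l).
 \]
\end{itemize}

We claim that the fibres of $F_{\mu}$ are invariant. Let $\xi$ lie in a
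compact set, so that $|\zeta|^{-\kappa_j}$ is comparable to $e^{T'}$.
The eigenvalues of $e^{T'}f$ form clusters indexed by $\nbigp_j$. Their
diameters tend to $0$, and their mutual distances are bounded below.
Surround them by circles of a fixed small radius. In a unitary frame
which makes $f$ triangular, the nilpotent part has the norm $n_H$. So
the resolvent of $e^{T'}f$ on these circles has $H$-norm at most
$C(1+e^{T'}n_H)^{r-1}$. By Cauchy's formula the same bound holds for
$|g|_H$ $(g\in\nbigr_j)$. By (\ref{eq;H}) and $T'-T=o(T)$, it follows
that $T^{-1}\log^+|g|_H\to0$ in measure. On the other hand, in an
eigenbasis of $u$,
\[
 |g|_H^2=\sum_{i,i'}e^{2T(u_i-u_{i'})}|g_{ii'}|_k^2.
\]
Hence $\overline{g}$ has no component which raises the eigenvalue of
$u_{\infty}$. This proves the claim.

Let $\mu_+$ be the largest eigenvalue, so that
$u_{\infty}=\mu_+\id-\int_{-\infty}^{\mu_+}\Pi_{\mu}\,d\mu$. The lower
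limit in the lemma is at least
\[
 \mu_+\int\tr K_0(k_{\infty})
 +\int_{-\infty}^{\mu_+}d\mu\int
 \Bigl(2|\del_{\zbar}\Pi_{\mu}|^2
 -\tr\bigl(\Pi_{\mu}K_0(k_{\infty})\bigr)\Bigr).
\]
This is non-negative by Lemma \ref{lem;degree}.
\hfill\qed

\subsubsection{Proof of Proposition \ref{prop;local}}

Let $\Phi(x)$ be the mean of $|l|^2$ on $|\zeta|=e^x$. For
$x_q+\sqrt{T}\leq x\leq0$, integrate (\ref{eq;l}) over the disc
$|\zeta|\leq e^x$. By Lemma \ref{lem;k} and Lemma \ref{lem;flux}, we get
$\Phi'(x)\geq-o(T)$, uniformly in $x$. Since $\Phi(0)=o(T^2)$, we have
$\Phi(x)=o(T^2)$ on this interval.

The function $\phi_i:=\log|e_i|_H-\alpha_i+w_i(a)x$ is subharmonic on
the punctured disc, and it vanishes for $x=0$. On the interval above,
$\phi_i\leq|l|+o(T)$. By the mean value inequality, $\phi_i\leq o(T)$ on
the circle $x=x_q/2$. The maximum principle now gives
$\phi_i\leq o(1)|x|$ for $x_q/2\leq x\leq0$. The same holds for
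$\phi_i^{\ast}:=\log|e_i^{\ast}|_H+\alpha_i-w_i(a)x$. Since
$\phi_i+\phi_i^{\ast}\geq0$, both tend to $0$.
\hfill\qed

\vspace{.1in}

Adding the same constant to all $\alpha_i$ multiplies $H$ by a
constant. So $w(a)$ depends only on $a$ modulo $(1,\ldots,1)$, and in
Proposition \ref{prop;local} it is enough that $\alpha/\log t\to a$
modulo this vector.

\section{Limiting flows}

We return to the global situation of \S\ref{subsection;notation}.

\subsection{The convex function}
\label{subsection;V}

For $P\in D$, choose a coordinate disc $U_P=\{|z|\leq1\}$ centred at
$P$, so small that it contains no other point of $D$ and that $L$ has
holomorphic frames of $k_{\ast}$-norm $1$ over it. Choose $n_P$ such
that the eigenvalues of $\theta$ are single valued in
$\zeta=z^{1/n_P}$. The frames of $L$ induce a frame $e_1,\ldots,e_r$ of
the pull back of $E$, as in \S\ref{section;local}. Let $\nbigv^P$ and
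$w^P$ be the associated functions.

Each index $i$ belongs to a point $Q\in p^{-1}(P)$, and hence to a
component $c(i)$. For $a\in\real^m$ put $a^P:=(a_{c(i)})\in\real^r$.
We define
\[
 V(a):=\sum_cd_ca_c+\sum_{P\in D}\frac{1}{n_P}\nbigv^P(a^P),
 \qquad
 w_Q(a):=\frac{1}{n_P}\sum_{i\in Q}w^P_i(a^P).
\]
The right hand side of (\ref{eq;ode}) is then the Lipschitz function
\[
 \gamma_c(a):=\frac{2\pi}{A_c}
 \Bigl(\sum_{Q\in\Dtilde\cap\Sigma_c}w_Q(a)-d_c\Bigr).
\]

\begin{prop}
\label{prop;stable}
Suppose that $(E,\delbar_E,\theta)$ is stable of degree $0$. Then $V$
induces a proper function on $\real^m/\real(1,\ldots,1)$ which is
bounded below. The map $w$ is constant on the set of its minimum points.
\end{prop}
\pf
Order the components in any way. Let $E_c\subset E$ be the
$\theta$-invariant subbundle which corresponds to
$\Sigma_1\cup\cdots\cup\Sigma_c$. At each $P$ order the $e_i$
compatibly, and take $\nu_i$ as in Lemma \ref{lem;lower}. For the metric
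$p_{\ast}k_{\ast}$, a generator of $\det(E_c/E_{c-1})$ at $P$ has norm
comparable to $\prod_{c(i)=c}|\zeta|^{\nu_i}$. Hence
\[
 \deg(E_c/E_{c-1})=d_c-\sum_P\frac{1}{n_P}\sum_{c(i)=c}\nu_i.
\]
By Lemma \ref{lem;lower},
\[
 V(a)\geq\sum_ca_c\deg(E_c/E_{c-1})
 =-\sum_{c<m}(a_{c+1}-a_c)\deg(E_c).
\]
In particular the convex function $V$ is bounded below on each line in
the direction $(1,\ldots,1)$, so it is constant there. Choosing the
order so that $a_c$ increases, and using $\deg(E_c)\leq-1$, we get
$V(a)\geq\max a_c-\min a_c$.

On a segment joining two minimum points, $V$ is constant. So each
convex summand $\nbigv^P$ is affine there. The gradient of a convex
$C^1$-function is constant along any segment on which the function is
affine. Hence each $w^P$ is constant on the segment.
\hfill\qed

\subsection{The abelian heat flow}
\label{subsection;abelian}

The metric of $\Sigma$ has conical singularities at the ramification
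points. Let $e^{s\Delta}$ be the heat semigroup of its Dirichlet form.
We use its standard properties. It preserves positivity and contracts
the norm of finite measures. We have
$\|e^{s\Delta}\mu\|_{L^1}\leq Ce^{-\epsilon s}\|\mu\|$ if $\mu$ has mass
$0$ on each component, and smooth $2$-forms have bounded heat
potentials in bounded time. Points have capacity $0$. So a locally
bounded solution of the heat equation on $\Sigma\setminus\Dtilde$ is a
solution on $\Sigma$.

For $w=w(a)$, write $k^w=e^{2u^w}k_{\ast}$. The total curvature of
$k^w$ on $\Sigma_c$ is $2\pi(d_c-\sum w_Q)$. So $K_0(k^w)=-\gamma(a)$,
where $\gamma(a)$ is regarded as a locally constant function. For
$u_0\in L^1(\Sigma)$, the abelian heat flow with the weights $w$ and the
initial metric $k_0=e^{2u_0}k_{\ast}$ is $k(s)=e^{2u(s)}k_{\ast}$, where
\begin{equation}
\label{eq;abelian}
 u(s)=u^w+s\gamma(a)+e^{s\Delta}(u_0-u^w).
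\end{equation}

We now define the initial metric in Theorem \ref{thm;main}. On each
fibre of $E$, solve
\[
 \eta^{-1}\del_{\sigma}\eta
 =-2\sqrt{-1}\Lambda[\theta,\theta^{\dagger}_{\eta}],
 \qquad\eta(0)=h_0.
\]
The proof of Lemma \ref{lem;basic}, without the Laplacian, shows that
$|f|$, $|e_i|$ and $|e_i^{\ast}|$ are non-increasing in $\sigma$. So
$\eta(\sigma)$ exists for all $\sigma\geq0$, and it is smooth on $X$. By
fact (b) in the proof of Theorem \ref{thm;decoupling},
$\log|\pi_i|_{\eta(\sigma)}$ decreases to $0$ on $X\setminus D$. The
quotient metrics of $L$ increase, and they are bounded by the
restriction of $h_0$ to the eigenline. Let $k_0=e^{2u_0}k_{\ast}$ be
their limit. By dominated convergence, the logarithms converge in $L^1$,
and $\log|\pi_i|_{\eta(\sigma)}\to0$ in $L^1$.

\section{Convergence to the limiting flows}

\subsection{Estimates uniform in time}

We regard the $\log|\pi_i|_{h_t(s)}$ as one function $\varpi_t(s)\geq0$
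on $\Sigma\setminus\Dtilde$. For a frame $e$ of $L$ we have
\[
 |e^{\ast}|_{h_t}=e^{-u_t}|e|_{k_{\ast}}^{-1},\qquad
 |e|_{h_t}=e^{u_t+\varpi_t}|e|_{k_{\ast}}.
\]
The function $u_t$ is smooth on $\Sigma$. Let $\ell_Q$ be the order of
the pole of the eigenprojection at $Q$, so that
$\varpi_t+\ell_Q\log|z_Q|$ is smooth near $Q$. Put
$\Omega=\sqrt{-1}R(k_{\ast})$. By Lemma \ref{lem;basic},
\begin{equation}
\label{eq;nu}
 \nu_t:=(\del_s-\Delta)u_t\,dA+\Omega\geq0,
 \qquad
 \nu_t+(\del_s-\Delta)\varpi_t\,dA\leq2\pi\sum_Q\ell_Q\delta_Q,
\end{equation}
where $\delta_Q$ is the Dirac measure. Integrating, for $s<s'$ we obtain
\begin{equation}
\label{eq;mass}
 \int_s^{s'}\!\!\int_{\Sigma}\nu_t
 \leq C(s'-s)+\int_{\Sigma}\varpi_t(s)\,dA.
\end{equation}

\begin{lem}
\label{lem;uniform}
There is $C$ such that, for all $t\geq1$ and $s,s'\geq0$,
\[
 \|\varpi_t(s)\|_{L^1}+\|u_t(s)-\alpha_t(s)\|_{L^1}\leq C,
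 \qquad
 |\alpha_t(s')-\alpha_t(s)|\leq C(1+|s'-s|).
\]
\end{lem}
\pf
Let $g$ be smooth on $\Sigma\setminus\Dtilde$ and equal to
$-\ell_Q\log|z_Q|$ on a disc about each $Q$. By (\ref{eq;nu}), the
form $(\del_s-\Delta)(\varpi_t-g)\,dA$ is bounded above by a fixed
smooth form. So $\varpi_t-g\leq C$ for $s\leq1$. For $s\geq1$, the same
bound holds outside the discs by Theorem \ref{thm;decoupling}. It holds
inside by the maximum principle. This bounds $\|\varpi_t\|_{L^1}$.

By (\ref{eq;mass}), the mass of $\nu_t$ on any unit time interval is
bounded. The remaining estimates follow from Duhamel's formula for
$u_t$ and the exponential decay of $e^{s\Delta}$.
\hfill\qed

\subsection{Limits on bounded time intervals}

\begin{prop}
\label{prop;window}
Let $t\to\infty$ along a sequence, and put $\alpha:=\alpha_t(s_t)$.
Suppose that $\alpha/\log t\to a$ modulo $(1,\ldots,1)$, and that either
$s_t=0$ for all $t$, or $s_t\to\infty$. Put $I=(0,\infty)$ in the first
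case, and $I=\real$ in the second. Then, along a subsequence,
$\Psi_{\alpha}^{\ast}h_t(s_t+s)$ converges in
$C^{\infty}_{\rm loc}((X\setminus D)\times I)$ to
$p_{\ast}(e^{2u(s)}k_{\ast})$, where
\[
 u(s)=u^{w(a)}+s\gamma(a)+v(s)
\]
and $v$ solves the heat equation on $\Sigma\times I$. Moreover
$u_t(s_t+s)-\alpha\to u(s)$ in $L^1$ for $s\in I$. If $s_t\to\infty$,
then $v=0$, and hence
\begin{equation}
\label{eq;step}
 \htilde_t(s_t)\to p_{\ast}k^{w(a)},
 \qquad
 \alpha_t(s_t+1)-\alpha_t(s_t)\to\gamma(a).
\end{equation}
\end{prop}
\pf
By Lemma \ref{lem;uniform} and Proposition \ref{prop;compact}, a
subsequence converges to a limit of the stated form, where $v$ solves
the heat equation on $(\Sigma\setminus\Dtilde)\times I$. We must show
that $v$ is locally bounded near $\Dtilde$.

Put $h_{\alpha}=p_{\ast}(e^{2\alpha}k_{\ast})$. For $P\in D$, let $H$ be
the solution of $K_t(H)=0$ on $U_P$ which equals $h_{\alpha}$ on the
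boundary. The equation is conformally invariant, so the pull back of
$H$ to the $\zeta$-disc is the metric of Proposition \ref{prop;local}.
By (\ref{eq;H}),
\[
 \delta(H,h_{\alpha})\leq C\bigl(1+\bigl|\log|z|\bigr|\bigr).
\]
By Lemma \ref{lem;uniform}, the function
$\delta(h_t(s_t+s),h_{\alpha})$ is bounded in $L^1(U_P)$ for bounded
$s$. Hence so is $\delta(h_t(s_t+s),H)$. This last function is smooth
and non-negative on $U_P\times I$, and it is a subsolution by
(\ref{eq;comparison}). By the mean value inequality,
\begin{equation}
\label{eq;close}
 \delta(h_t(s_t+s),H)\leq C
\end{equation}
on $\{|z|\leq1/2\}$, locally uniformly in $s\in I$.

Now let $t\to\infty$ in (\ref{eq;close}). Proposition \ref{prop;local}
shows that $u+w_i^P(a^P)\log|\zeta|$ is locally bounded on the $i$-th
sheet. In particular, $w_i^P(a^P)$ is the same for all $i\in Q$. The
number of these $i$ is the ramification index of $Q$, so
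$u+w_Q(a)\log|z_Q|$ is locally bounded. Thus $v$ is locally bounded, and
it solves the heat equation on $\Sigma$. By (\ref{eq;close}) we also
have $|u_t(s_t+s)-\alpha|\leq C(1+|\log|z||)$, which gives the
convergence in $L^1$.

Suppose that $s_t\to\infty$. The means of $u(0)$ and $u^{w(a)}$ on each
component vanish, and hence so do those of $v(s)$. By Lemma
\ref{lem;uniform}, $\|v(s)\|_{L^1}$ is bounded on $\real$. Since
$v(s)=e^{S\Delta}v(s-S)$ for every $S>0$, we get $v=0$.
\hfill\qed

\subsection{Proof of Theorem \ref{thm;main}}

\subsubsection{Bounded times}

We apply Proposition \ref{prop;window} with $s_t=0$. Since
$\alpha_t(0)$ is independent of $t$, we have $a=0$. Let $u(s)$ be a
limit of $u_t(s)$ along a subsequence. It is enough to show that
$u(s)\to u_0$ in $L^1$ as $s\to0$, for then $u$ is given by
(\ref{eq;abelian}).

Fix $\sigma>0$. The family $\eta(t^2s)$ has $\nbigd=K_0(\eta(t^2s))$.
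For $s\leq\sigma/t^2$, this is bounded on $X$ by a constant
$C_{\sigma}$. By (\ref{eq;comparison}),
\[
 \sup_X\delta\bigl(h_t(\sigma/t^2),\eta(\sigma)\bigr)
 \leq C_{\sigma}\sigma/t^2\longrightarrow0.
\]
Duhamel's formula and (\ref{eq;mass}) give
\[
 \bigl\|u_t(s)-e^{(s-\sigma/t^2)\Delta}u_t(\sigma/t^2)\bigr\|_{L^1}
 \leq Cs+\|\varpi_t(\sigma/t^2)\|_{L^1}.
\]
Let first $t\to\infty$, and then $\sigma\to\infty$. By
\S\ref{subsection;abelian} we obtain
$\|u(s)-e^{s\Delta}u_0\|_{L^1}\leq Cs$. This proves (i).

\subsubsection{Times of order $\log t$}

Put $T=\log t$ and $a_t(\tau):=\alpha_t(\tau T)/T$. By Lemma
\ref{lem;uniform},
\begin{equation}
\label{eq;lip}
 |a_t(\tau')-a_t(\tau)|\leq C(|\tau'-\tau|+T^{-1}).
\end{equation}
Since (\ref{eq;step}) applies to arbitrary sequences, we have
\[
 \alpha_t(s+1)-\alpha_t(s)-\gamma\bigl(\alpha_t(s)/T\bigr)\to0,
\]
uniformly for those $s\geq\sqrt{T}$ at which $\alpha_t(s)/T$ lies in a
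given bounded set modulo $(1,\ldots,1)$. We sum over unit steps, and
use (\ref{eq;lip}) for $s<\sqrt{T}$. This gives
\begin{equation}
\label{eq;integral}
 a_t(\tau+\tau')-a_t(\tau)
 =\int_{\tau}^{\tau+\tau'}\gamma(a_t(\sigma))\,d\sigma+o(1).
\end{equation}
The error is uniform in $\tau$, as long as $\tau'$ is bounded and
$a_t(\tau)$ is bounded modulo $(1,\ldots,1)$. We have $a_t(0)\to0$, and
$\gamma$ is Lipschitz. So Gronwall's inequality gives
$a_t(\tau)\to a(\tau)$ locally uniformly. The convergence of the
metrics follows from (\ref{eq;step}). This proves (ii).

\subsubsection{Later times}

We work modulo $(1,\ldots,1)$. By Proposition \ref{prop;stable}, the
set $B=\{V\leq V(0)+1\}$ is compact, and $w^{\infty}$ is well defined.
At a minimum point $\gamma=0$, so $k^{w^{\infty}}$ is flat.

Let $0<\epsilon<1/2$. The equation (\ref{eq;ode}) is the gradient flow
of the convex function $V$. So there is $\tau_0>0$ such that every
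trajectory starting in $B$ satisfies $V<\min V+\epsilon$ from the time
$\tau_0$ on. By (\ref{eq;integral}) and Gronwall's inequality, the
following holds for all large $t$:
\[
 a_t(\tau)\in B\quad\Longrightarrow\quad
 V(a_t(\tau+\tau'))<\min V+2\epsilon
 \quad(\tau_0\leq\tau'\leq2\tau_0).
\]
By induction, $V(a_t(\tau))<\min V+2\epsilon$ for all
$\tau\geq\tau_0$. Hence, if $s_t/T\to\infty$, the points
$\alpha_t(s_t)/T$ stay in $B$ and accumulate only at minimum points of
$V$. By (\ref{eq;step}), we obtain
$\htilde_t(s_t)\to p_{\ast}k^{w^{\infty}}$. This proves (iii).
\hfill\qed

\end{document}
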